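\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\res}{res}
\newcommand{\En}{\mathbf{H}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\KL}{\mathbf{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Large sets of permutations with small product]{Large subsets of symmetric and alternating groups with small product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a polynomial Freiman--Ruzsa theorem for large sets of permutations. If $A,B \subseteq \Sym(n)$ and $|AB| \leq K|A|^{1/2}|B|^{1/2}$, then $A$ and $B$ are each covered by $K^C(\log n)^{Cn}$ cosets of a direct product of alternating groups which is no larger than either of them. Here $C$ is an absolute constant, and a factor of the form $(\log n)^{Cn}$ is necessary. It follows that cosets of these subgroups are the only obstruction to the growth of products of arbitrary subsets of $G=\Alt(n)$ of size at least $|G|^{\gamma}$.
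\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group. For subsets $A,B$ of $G$ put $AB=\{ab : a \in A,\ b \in B\}$. We think of a subset as large if it has at least $|G|^{\gamma}$ elements, where $\gamma>0$ is fixed, and we ask how products of large subsets of $G=\Alt(n)$ behave.

For normal subsets, that is, unions of conjugacy classes, much is known. By Liebeck and Shalev \cite{LS} a bounded power of a large normal subset is $G$, and Mar\'oti and Pyber \cite{MP} extended this to distinct factors. Garonzi and Mar\'oti \cite{GM} showed that four normal subsets of size at least $|G|^{1/2+\varepsilon}$ suffice when $n$ is large, and asked about three. Dona \cite{Dona} proved that three normal subsets of size at least $|G|^{1-\delta}$ suffice for some $\delta>0$. Keller, Lifshitz, Marmor and Sheinfeld \cite{KLMS} proved that, again for some $\delta>0$, the square of a class of size at least $|G|^{1-\delta}$ contains $G \setminus \{1\}$. Arbitrary subsets are known to grow when they are multiplied by normal subsets \cite{DMP} or by suitable conjugates \cite{GLPS, Lifshitz}.

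If the sets are arbitrary and may not be conjugated, then there need be no growth at all, because $G$ has large subgroups. The basic question is whether subgroups are the only obstruction. For simple groups of Lie type of bounded rank, the product theorem of Helfgott \cite{H1}, Breuillard, Green and Tao \cite{BGT1} and Pyber and Szab\'o \cite{PS} says that generating sets grow by a power. Examples of Pyber and Spiga show that this is false for $\Alt(n)$, see the introduction of \cite{H2}. The substitute found by Helfgott \cite[Theorem 1.4]{H2}, building on \cite{HS}, concerns products of $n^{O(1)}$ factors. The structure theorem of \cite{BGT2} applies in every group, but gives no effective bound in terms of the doubling constant. Polynomial bounds are known in elementary abelian $2$-groups by the work of Gowers, Green, Manners and Tao \cite{GGMT}. Closest to our subject, Keevash and Lifshitz \cite{KL} obtained analogues of the polynomial Freiman--Ruzsa theorem and of Bogolyubov's lemma in $\Alt(n)$. Their work concerns sets of density at least $e^{-O(n)}$, and so of size $|G|^{1-o(1)}$.

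Here we answer the question for all large sets, with polynomial bounds. Call a subgroup $H$ of $\Sym(n)$ \emph{standard} if $H=H_1 \times \cdots \times H_t$, where $t \geq 0$, the $H_j$ have disjoint supports, and each $H_j$ is a group $\Alt(m_j)$, $m_j \geq 5$, acting diagonally on one or more copies of $\{1,\ldots,m_j\}$. All logarithms are natural.

\begin{theorem} \label{main}
There is an absolute constant $C$ with the following property. Let $n \geq 3$, let $K \geq 1$, and let $A,B$ be nonempty subsets of $\Sym(n)$ with $$|AB| \leq K|A|^{1/2}|B|^{1/2}.$$ Then there is a standard subgroup $H$ with $|H| \leq \min\{|A|,|B|\}$ such that $A$ is covered by at most $K^C(\log n)^{Cn}$ left cosets of $H$, and $B$ is covered by at most $K^C(\log n)^{Cn}$ right cosets of $H$.
\end{theorem}

Conversely, if $|H| \leq \min\{|A|,|B|\}$ and $A$, $B$ are covered by $T$ left, respectively right, cosets of $H$, then $|AB| \leq T^2|A|^{1/2}|B|^{1/2}$. Note that $(\log n)^{Cn}=n!^{o(1)}$. So the theorem applies to sets far smaller than $|G|^{\gamma}$, and it allows $K$ to be a small power of $|A|$. It has no content for sets of size below $(\log n)^{Cn}$, nor for the dense sets studied in \cite{KL}. Nothing is assumed about the group generated by $A$ and $B$, and the proof uses neither characters nor the classification of finite simple groups.

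We deduce that large sets which avoid the cosets of standard subgroups multiply much as large normal sets do.

\begin{theorem} \label{growth}
For any $\gamma>0$ and $0<\varepsilon<1/2$ there exist $\delta>0$ and $N \in \mathbb{N}$ such that the following holds for $G=\Alt(n)$, $n \geq N$. Let $A$ be a nonempty subset of $G$ such that $|A \cap gH| \leq |G|^{-\gamma}|A|$ for every $g \in G$ and every standard subgroup $H$ of order at most $|G|^{1-\varepsilon}$. Then $$|AX| \geq |G|^{\delta}|X|$$ for every $X \subseteq G$ with $|X| \leq |G|^{1-2\varepsilon}$. In particular the product of any $k>1/\delta$ such sets $A_1,\ldots,A_k$ has more than $|G|^{1-2\varepsilon}$ elements.
\end{theorem}

The product need not be the whole of $G$, since a point stabilizer satisfies the hypothesis when $\gamma<\varepsilon$.

The factor $(\log n)^{Cn}$ in Theorem \ref{main} cannot be improved, apart from the value of $C$, even when $K=1$. Let $q=\lfloor \log n/\log\log n \rfloor$, $m=\lfloor n/q \rfloor$, $\Lambda=n\log\log n$ and $A=B=\Sym(q) \wr \Sym(m)$. The base group and the top group both have order $e^{(1+o(1))\Lambda}$. Suppose that $H$ is standard, $|H| \leq |A|$, and $J=A \cap H$ has index at most $e^{\Lambda/10}$ in $A$. Let $\Sigma$ consist of one nontrivial orbit of each factor of $H$, so that $H$ is faithful on $\Sigma$. Then $J$ meets the base group in at most $q^{|\Sigma|}$ elements, whence $|\Sigma| \geq (0.9-o(1))n$. As $|H| \leq |A|$, only $o(n)$ points of $\Sigma$ lie in $H$-orbits longer than $\sqrt n$. Thus at least $(0.9-o(1))m$ blocks have at most $\sqrt n$ images under $J$. The image of $J$ in the top group therefore has order at most $e^{(0.55+o(1))\Lambda}$, which is a contradiction for large $n$.

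An exponential factor would be needed even if all subgroups were allowed. Let $p$ be a prime, $s=\lfloor \sqrt p \rfloor$, $d=\lfloor n/p \rfloor$, and let $A=B=\{1,\ldots,s\}^d \subseteq (\mathbb{Z}/p\mathbb{Z})^d \leq \Sym(n)$. Here we may take $K=2^d$. A subgroup of order at most $|A|$ meets $(\mathbb{Z}/p\mathbb{Z})^d$ in a subspace of dimension at most $d/2$, so at least $s^{d/2}$ of its cosets are required to cover $A$. If $p$ is fixed and large in terms of $C$, this exceeds $K^C$ by a factor exponential in $n$.

Here is the plan of the paper. Sections \ref{approx} and \ref{entropy} collect the known results that we use. In Section \ref{random} we prove two lemmas on arbitrary sets of permutations. The first (Lemma \ref{cycles}) produces permutations with few cycles, and hence with small centralizers. In Section \ref{points} we attach an entropy to every set of points and, by counting conjugates of such permutations, show that an approximate group splits as an approximate direct product in many ways. In Section \ref{proofmain} we recover a standard subgroup from these splittings and prove Theorem \ref{main}. Theorem \ref{growth} is deduced in Section \ref{proofgrowth}.

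\section{Background on approximate groups} \label{approx}

A finite subset $A$ of a group is a \emph{$K$-approximate group} if $1 \in A=A^{-1}$ and $A^2$ is covered by at most $K$ left translates of $A$. In this case $|A^k| \leq K^{k-1}|A|$ for all $k \geq 1$. The next result is contained in \cite[Theorem 4.6]{T1}.

\begin{theorem}[Tao] \label{tao}
Let $A,B$ be nonempty finite subsets of a group, and let $K \geq 1$ be such that $|AB| \leq K|A|^{1/2}|B|^{1/2}$. There are $K'=(2K)^{O(1)}$, a $K'$-approximate group $P$ with $|P| \leq K'|A|^{1/2}|B|^{1/2}$, and a set $T$ with $|T| \leq K'$, such that $A \subseteq TP$ and $B \subseteq PT$.
\end{theorem}

For Theorem \ref{growth} we also need the weighted Balog--Szemer\'edi--Gowers theorem, which goes back to Bourgain and Gamburd, see \cite[Lemma 1.4.1]{T2}. Norms are taken with respect to counting measure.

\begin{theorem} \label{bsg}
Let $\nu$ be a symmetric probability measure on a finite group and let $K \geq 2$. If $\|\nu*\nu\|_2>\|\nu\|_2/K$, then there are a $K^{O(1)}$-approximate group $P$ and an element $x$ such that $|P| \leq K^{O(1)}\|\nu\|_2^{-2}$ and $\nu(xP) \geq K^{-O(1)}$.
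\end{theorem}

\section{Background on entropy and Boolean functions} \label{entropy}

We write $\En$ for Shannon entropy, $\MI$ for mutual information and $\KL(\cdot\|\cdot)$ for relative entropy, and refer to \cite{CT} for their basic properties. By Pinsker's inequality, two distributions at total variation distance $\theta$ have relative entropy at least $2\theta^2$.

Let $\Omega=\{1,\ldots,n\}$. Permutations act on the left. If $\sigma$ is a random permutation of $\Omega$, then $h(U)=\En(\sigma|_U)$ is a monotone submodular function of $U \subseteq \Omega$. Shearer's inequality \cite{CGFS} reads as follows.

\begin{lemma}[Shearer] \label{shearer}
If $Q$ is a random subset of $\Omega$ which contains each point of $U$ with probability at least $\theta$, then $\theta h(U) \leq \E h(Q)$.
\end{lemma}

Let $\Sigma$ be a finite set. A \emph{random triple} $(W_1,W_2,W_3)$ of subsets of $\Sigma$ is obtained by choosing $\{i : p \in W_i\}$, independently for each $p \in \Sigma$, uniformly among the six nonempty proper subsets of $\{1,2,3\}$. Each $W_i$ is a uniformly random subset of $\Sigma$, the intersection of the three sets is empty, and their union is $\Sigma$. We will use Kalai's robust form of Arrow's theorem \cite{Kalai}, which rests on \cite{FKN}; see also \cite[Section 2.5]{OD}.

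\begin{theorem}[Kalai] \label{arrow}
There is an absolute constant $0<\eta_0<1$ such that the following holds. Let $f$ be a $\{0,1\}$-valued function on the subsets of $\Sigma$, and suppose that $f(W_1)=f(W_2)=f(W_3)$ with probability at most $\eta_0$ for a random triple. Then there is $p \in \Sigma$ such that $f$ agrees with one of the functions $W \mapsto 1_{p \in W}$, $W \mapsto 1_{p \notin W}$ on at least $9/10$ of the subsets of $\Sigma$.
\end{theorem}

\section{Two lemmas on random permutations} \label{random}

From now on $n$ is larger than a suitable absolute constant and $\lambda=\log n$. Implied constants are absolute unless a subscript indicates otherwise.

The extremal choice in the next proof combines two familiar devices: passing to a spread subfamily, as in \cite{KZ}, and conditioning to remove correlations, as in \cite{RT}.

\begin{lemma} \label{cycles}
Let $X$ be a nonempty subset of $\Sym(n)$. There is a nonempty $Y \subseteq X$ with $\log|Y| \geq \log|X|-O(n\log\lambda)$ and with the following property. If $S$ is the set of points at which the elements of $Y$ do not all agree, then for some $a,b \in Y$ the set $S$ is a union of at most $2n/\lambda$ cycles of $b^{-1}a$.
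\end{lemma}

\begin{proof}
Put $c=1+10\log\lambda$. For nonempty $Y \subseteq X$ let $f(Y)$ be the number of points at which all elements of $Y$ agree, let $\sigma$ be uniform on $Y$, and set
$$\Psi(Y)=\log|Y|+cf(Y)-\frac{1}{\lambda}\sum_{v \in \Omega}\big(\En(\sigma v)+\En(\sigma^{-1}v)\big).$$
Choose $Y$ maximizing $\Psi$. Comparison with $X$ gives $\log|Y| \geq \log|X|-(c+2)n$.

Let $t$ be any function of $\sigma$, and let $Y_t$ be the level set of $t$ containing $\sigma$. We have $\E\Psi(Y_t) \leq \Psi(Y)$ and $\E\log|Y_t|=\log|Y|-\En(t)$, so
\begin{equation} \label{pin}
c\,\E\big(f(Y_t)-f(Y)\big)+\frac{1}{\lambda}\sum_{v \in \Omega}\big(\MI(\sigma v;t)+\MI(\sigma^{-1}v;t)\big) \leq \En(t).
\end{equation}
All terms on the left are nonnegative. Let $p \in S$, suppose that the event $\sigma p=v$ has probability $\rho>0$, and let $t$ be its indicator. Then (\ref{pin}) gives $c\rho \leq \En(t) \leq \rho\log(e/\rho)$, that is, $\rho \leq \lambda^{-10}$. All elements of $Y$ map $S$ onto the same set $S'$. So for $p \in S$ and $v \in S'$ the random points $\sigma p$ and $\sigma^{-1}v$ take no value with probability greater than $\lambda^{-10}$.

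Let $\tau$ be an independent copy of $\sigma$. Put $\pi_i=\sigma$ for even $i$ and $\pi_i=\tau^{-1}$ for odd $i$. Fix $p_0 \in S$ and define $p_{i+1}=\pi_ip_i$, so that these points lie alternately in $S$ and $S'$. Let $t_i=(p_0,\ldots,p_i)$. Given $t_i$, the permutations $\sigma$ and $\tau$ are independent, and each is uniform among the elements of $Y$ having the values that $t_i$ prescribes for it. Let $E_i$ be the set of $v \in \Omega$ such that, for $\sigma v$ or for $\tau^{-1}v$, the conditional law given $t_i$ is at total variation distance more than $\theta=1/(4\lambda^2)$ from the unconditional law. Put $E_{-1}=\emptyset$.

When $\tau$ is fixed, $t_i$ is a function of $\sigma$ of entropy at most $i\lambda$, and its level sets are the sets described in the previous paragraph. The same holds with $\sigma$ and $\tau$ interchanged. Hence (\ref{pin}) and Pinsker's inequality give
$$\E|E_i| \leq \frac{i\lambda^2}{\theta^2} \leq 32\lambda^7 \qquad (i \leq 2\lambda).$$
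The step from $p_{i-1}$ to $p_i$ imposes no condition on $\pi_i$, so $\pi_i$ has the same law given $t_i$ as given $t_{i-1}$. Therefore, if $p_i \notin E_{i-1}$, the law of $p_{i+1}$ given $t_i$ is within $\theta$ of a law whose atoms have mass at most $\lambda^{-10}$, and
$$\PP\big(p_{i+1} \in E_i \cup \{p_0\} \mid t_i\big) \leq \theta+(|E_i|+1)\lambda^{-10}.$$
By considering the first $i$ with $p_{i+1} \in E_i \cup \{p_0\}$, we see that such an $i<2\lfloor\lambda\rfloor$ exists with probability at most $2\lambda(\theta+33\lambda^{-3}) \leq 1/\lambda$. In particular $p_0$ lies in a cycle of $\tau^{-1}\sigma$ of length at most $\lambda$ with probability at most $1/\lambda$.

So for some $a,b \in Y$ at most $n/\lambda$ points of $S$ lie in cycles of $b^{-1}a$ of length at most $\lambda$. There are at most $n/\lambda$ longer cycles, and $b^{-1}a$ preserves $S$.
\end{proof}

For a partition $\mathcal{P}$ of a set put $y(\mathcal{P})=\sum_{P \in \mathcal{P}}|P|\log|P|$. At most $e^{y(\mathcal{P})}$ permutations of the set preserve every block of $\mathcal{P}$. The next lemma constructs a partition by means of the exponential race used by Li and El Gamal \cite{LE} in their functional representation lemma.

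\begin{lemma} \label{race}
Let $W,W',W''$ be sets of the same size $m \leq n$, and let $\sigma:W \to W'$ and $\tau:W' \to W''$ be independent random bijections. There are a partition $\mathcal{P}$ of $W$ and a nonempty set $F$ of possible values of $\sigma$ such that $f^{-1}f'$ preserves every block of $\mathcal{P}$ for all $f,f' \in F$, and
$$2\log|F|-y(\mathcal{P}) \geq 2\En(\sigma)+\En(\tau)-2\sum_{p \in W}\En(\tau\sigma p)-O(n\log\lambda).$$
\end{lemma}

\begin{proof}
We may assume that $m \geq 1$. Let $P_v$ be the law of $\tau v$ and $Q_p$ the law of $\tau\sigma p$. Let $\xi=(\xi_u)_{u \in W''}$ be independent exponential variables of mean $1$, independent of $\sigma$. Define $c:W' \to W''$ by letting $c(v)$ be the $u$ which minimizes $\xi_u/P_v(u)$. Then $c(v)$ has law $P_v$, and the minimum is exponential of mean $1$ and independent of $c(v)$. Write $y(c)$ for the value of $y$ on the partition of $W'$ into level sets of $c$.

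Let $v$ be uniform on $W'$ and independent of $\xi$. Then $c(v)$ is uniform on $W''$, because $\tau$ is a bijection. Hence
\begin{equation} \label{blocks}
\E y(c)=m\En(v \mid c(v),\xi) \leq m\En(v \mid c(v))=m\En(c(v) \mid v)=\sum_{v \in W'}\En(P_v).
\end{equation}

Now fix $p \in W$. List the $u$ with $Q_p(u)>0$ in increasing order of $\xi_u/Q_p(u)$, and let $J$ be the position of $c(\sigma p)$ in this list. Condition on $\sigma p=v$, $c(v)=u$ and $\xi_u/P_v(u)=s$. For $u' \neq u$ the variable $\xi_{u'}-sP_v(u')$ is then exponential of mean $1$, so $u'$ precedes $u$ with probability at most $sQ_p(u')P_v(u)/Q_p(u)$. Summing over $u'$ and averaging over $s$ gives
$$\E\big(J \mid \sigma p=v,\ c(v)=u\big) \leq 1+\frac{P_v(u)}{Q_p(u)}.$$
By Jensen's inequality and $\log(1+z) \leq \log z+1/z$ we obtain
$$\E\log J \leq \E\,\KL(P_{\sigma p}\|Q_p)+1=\En(Q_p)-\E\,\En(P_{\sigma p})+1.$$
Comparing the law of $J$ with the law on $\{1,\ldots,n\}$ proportional to $1/j$ shows that $\En(J) \leq \E\log J+\log(1+\lambda)$. Also $J$ and $\xi$ determine $c(\sigma p)$. Summing over $p$, we find
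\begin{equation} \label{colours}
\En(c\sigma \mid \xi) \leq \sum_{p \in W}\En(Q_p)-\sum_{v \in W'}\En(P_v)+O(n\log\lambda).
\end{equation}

Add (\ref{blocks}) to twice (\ref{colours}) and use $\sum_v\En(P_v) \geq \En(\tau)$. We may then fix $c$ so that
$$y(c)+2\En(c\sigma) \leq 2\sum_{p \in W}\En(Q_p)-\En(\tau)+O(n\log\lambda).$$
For some value $c_0$ of the map $c\sigma$, the set $F$ of possible values $f$ of $\sigma$ with $cf=c_0$ satisfies $\log|F| \geq \En(\sigma \mid c\sigma)=\En(\sigma)-\En(c\sigma)$. Let $\mathcal{P}$ consist of the level sets of $c_0$. Then $y(\mathcal{P})=y(c)$, and the lemma follows.
\end{proof}

\section{The entropy of a set of points} \label{points}

In this section and the next, until the proof of Theorem \ref{main} itself, $A$ is a fixed $K$-approximate group in $\Sym(n)$ and
$$\kappa=\log K+n\log\lambda.$$
For $U \subseteq \Omega$ let $h(U)$ be the entropy of the restriction to $U$ of a uniformly random element of $A$, and put $h(Q \mid U)=h(Q \cup U)-h(U)$. Thus $h(\Omega)=\log|A|$, and $h(Q \mid U)$ is increasing in $Q$ and decreasing in $U$. For $X \subseteq \Sym(n)$ let $\res_UX$ be the set of restrictions to $U$ of the elements of $X$, and let $X_{(U)}$ be the set of elements of $X$ that fix $U$ pointwise.

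We begin with an instance of the orbit-stabilizer principle for sets, compare \cite[Section 3]{HS}. It will only be used with $k$ bounded by an absolute constant.

\begin{lemma} \label{os}
Let $U \subseteq \Omega$ and $k \geq 2$.
\begin{enumerate}
\item $\log|\res_UA^k|=h(U)+O_k(\kappa)$.
\item $\log|(A^k)_{(U)}|=h(\Omega)-h(U)+O_k(\kappa)$.
\item $h(aU)=h(U)+O_k(\kappa)$ for all $a \in A^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a,b \in A$ agree on $U$, then $b^{-1}a \in (A^2)_{(U)}$. Hence
$$h(U) \leq \log|\res_UA^k|, \qquad h(\Omega)-h(U) \leq \log|(A^k)_{(U)}|.$$
Restrictions to $U$ correspond to left cosets of the pointwise stabilizer of $U$, so $|\res_UA^k|\,|(A^k)_{(U)}| \leq |A^{2k}| \leq K^{2k}|A|$. This gives (1) and (2). For (3), apply (2) to the inclusion $a(A^2)_{(U)}a^{-1} \subseteq (A^{2k+2})_{(aU)}$ and to the analogous inclusion for $a^{-1}$ and $aU$.
\end{proof}

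The action of a setwise stabilizer on a pointwise stabilizer by conjugation also plays a central role in \cite{HS}. Applied to a permutation with few cycles, it loses almost nothing.

\begin{lemma} \label{conj}
Suppose that $x \in A^4$ fixes $U$ pointwise and that $S$ is a union of at most $2n/\lambda$ cycles of $x$. Then $h(U)+h(S) \leq h(\Omega)+O(\kappa)$.
\end{lemma}

\begin{proof}
By the pigeonhole principle, at least $2^{-n}|A|$ elements $a$ of $A^2$ satisfy $aU=U$. For these, $axa^{-1} \in (A^8)_{(U)}$. By Lemma \ref{os}(2) there are an element $z$ and a set $M \subseteq A^2$ such that $\log|M| \geq h(U)-O(\kappa)$ and $axa^{-1}=z$ for all $a \in M$. Since $ax^jp=z^jap$, the restriction of $a \in M$ to a cycle of $x$ is determined by its value at one point of that cycle. Thus $|\res_SM| \leq n^{2n/\lambda}=e^{2n}$, and so $|(A^4)_{(S)}| \geq e^{-2n}|M|$. Now Lemma \ref{os}(2) gives $h(\Omega)-h(S) \geq h(U)-O(\kappa)$.
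\end{proof}

If $A$ were a standard subgroup, the set $\Sigma$ in the next lemma could be taken to consist of one nontrivial orbit of each factor.

\begin{lemma} \label{base}
There is $\Sigma \subseteq \Omega$ such that $h(\Sigma) \geq h(\Omega)-O(\kappa)$ and
$$h(W)+h(\Sigma \setminus W) \leq h(\Omega)+O(\kappa) \quad \text{for all } W \subseteq \Sigma.$$
\end{lemma}

\begin{proof}
For $\Sigma,\Sigma' \subseteq \Omega$ let $F(\Sigma,\Sigma')$ be the set of maps in $\res_{\Sigma}A$ with image $\Sigma'$. Choose the pair maximizing $\lambda^{-3|\Sigma|}|F(\Sigma,\Sigma')|$ and write $F=F(\Sigma,\Sigma')$. Comparison with $(\Omega,\Omega)$ gives $|F| \geq \lambda^{-3n}|A|$, so the first assertion follows from Lemma \ref{os}(1).

Put $q=\lceil n/\lambda \rceil$, so that $\binom{n}{q} \leq (e\lambda)^q$. If $Q \subseteq \Sigma$ has size $q$, then $\Sigma \setminus Q$ has at most $\binom{n}{q}$ images under $F$. By maximality, the members of $F$ have at most $\binom{n}{q}\lambda^{-3q}|F|$ restrictions to $\Sigma \setminus Q$.

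Let $W \subseteq \Sigma$. Group the members of $F$ according to their restrictions to $\Sigma \setminus W$ and choose a representative of each group. Let $f_*$ be the representative of $f$. Then $f_*^{-1}f$ is a permutation of $\Sigma$ fixing $\Sigma \setminus W$ pointwise.

Suppose that $f_*^{-1}f$ has at least $q$ cycles on $W$ for every $f \in F$, and let $Q_f$ consist of $q$ points of $W$ lying in distinct cycles. Then $f$ is determined by $Q_f$ and the restriction of $f$ to $\Sigma \setminus Q_f$. Indeed these data determine $f_*$, and hence the values of $f_*^{-1}f$ outside $Q_f$. At most one arrow is missing from each cycle, and it is restored by closing up the remaining path. Consequently
$$|F| \leq \binom{n}{q}^2\lambda^{-3q}|F| \leq (e^2/\lambda)^q|F|<|F|,$$
a contradiction. So some $f_*^{-1}f$ has fewer than $q$ cycles on $W$. Extend $f$ and $f_*$ to elements $a$ and $b$ of $A$, and apply Lemma \ref{conj} with $x=b^{-1}a$, $U=\Sigma \setminus W$ and $S=W$.
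\end{proof}

We fix such a set $\Sigma$.

\begin{lemma} \label{meet}
If $W,W' \subseteq \Sigma$ and $Q \subseteq \Omega$, then
$$h(Q \mid W \cap W') \leq h(Q \mid W)+h(Q \mid W')+O(\kappa).$$
\end{lemma}

\begin{proof}
By submodularity and Lemma \ref{base},
$$h(W)+h(W' \setminus W)-h(W \cup W') \leq h(W)+h(\Sigma \setminus W)-h(\Sigma)=O(\kappa).$$
Since $h(W') \leq h(W' \setminus W)+h(W \cap W')$, we get
$$h(W)+h(W') \leq h(W \cup W')+h(W \cap W')+O(\kappa).$$
Add this to $h(Q \cup (W \cap W'))+h(W \cup W') \leq h(Q \cup W)+h(Q \cup W')$, which holds by submodularity and monotonicity.
\end{proof}

The last lemma of this section extends every splitting of $\Sigma$ to a splitting of $\Omega$.

\begin{lemma} \label{split}
For every $W \subseteq \Sigma$ there is $\overline{W} \subseteq \Omega$ such that $\overline{W} \cap \Sigma=W$ and
$$h(\overline{W} \mid W)=O(\kappa), \qquad h(\Omega \setminus \overline{W} \mid \Sigma \setminus W)=O(\kappa).$$
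\end{lemma}

\begin{proof}
Apply Lemma \ref{cycles} to $X=(A^2)_{(W)}$, obtaining $Y$, $S$, $a$ and $b$. Put $U=\Omega \setminus S$, so that $W \subseteq U$. The elements of $Y$ agree on $U$, whence $|(A^4)_{(U)}| \geq |Y|$. By Lemma \ref{os}(2) this gives $h(U) \leq h(W)+O(\kappa)$, that is, $h(U \mid W)=O(\kappa)$.

Lemma \ref{conj}, applied to $b^{-1}a$, and Lemma \ref{base} give
$$h(U)+h(S) \leq h(\Sigma)+O(\kappa) \leq h(U)+h(\Sigma \cap S)+O(\kappa).$$
Thus $h(S \mid \Sigma \cap S)=O(\kappa)$. Since $\Sigma \cap S \subseteq \Sigma \setminus W$, also $h(S \mid \Sigma \setminus W)=O(\kappa)$. The set $\overline{W}=(U \setminus \Sigma) \cup W$ is contained in $U$, and its complement is contained in $S \cup (\Sigma \setminus W)$, so it has the required properties.
\end{proof}

We fix one such set $\overline{W}$ for each $W \subseteq \Sigma$.

\section{Proof of Theorem \ref{main}} \label{proofmain}

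Two further lemmas are needed. The first finds the orbits of the standard subgroup on $\Sigma$, and the second attaches the remaining points to these orbits.

\begin{lemma} \label{young}
There is a partition $\mathcal{P}$ of $\Sigma$ with $y(\mathcal{P}) \leq h(\Omega)+O(\kappa)$ such that at least $e^{-O(\kappa)}|A|$ elements of $A^8$ preserve every block of $\mathcal{P}$.
\end{lemma}

\begin{proof}
Let $M$ be the set of permutations of $\Sigma$ induced by the elements $a \in A^2$ with $a\Sigma=\Sigma$. By the pigeonhole principle $|M| \geq 2^{-n}|\res_{\Sigma}A|$, so $\log|M| \geq h(\Omega)-O(\kappa)$. Let $\sigma$ and $\tau$ be independent and uniform on $M$, and let $\zeta=\tau\sigma$.

For $W \subseteq \Sigma$ and a partition $\mathcal{P}$ of $W$, let $N(W,\mathcal{P})$ be the number of restrictions to $W$ of the elements of $A^4$ which fix $\Sigma \setminus W$ pointwise and preserve every block of $\mathcal{P}$. Let $\beta(W)$ be the maximum over $\mathcal{P}$ of $2\log N(W,\mathcal{P})-y(\mathcal{P})$.

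Put $V=\Sigma \setminus W$ and $t=(\sigma|_V,\tau|_{\sigma V})$. Given $t$, the sets $\sigma W$ and $\zeta W$ are determined, and $\sigma|_W$ and $\tau|_{\sigma W}$ are independent random bijections. Apply Lemma \ref{race} to them. The members of the resulting set $F$ extend to elements of $A^2$ which agree on $V$, so $N(W,\mathcal{P}) \geq |F|$. Averaging over $t$, we obtain
$$\beta(W) \geq 2\En(\sigma \mid t)+\En(\tau \mid t)-2\sum_{p \in W}\En(\zeta p \mid t)-O(\kappa).$$
By parts (1) and (3) of Lemma \ref{os}, both $\En(\sigma \mid t)$ and $\En(\tau \mid t)$ are at least $h(\Omega)-h(V)-O(\kappa)$. Moreover $t$ determines $\zeta|_V$. Hence
\begin{equation} \label{beta}
\beta(W) \geq 3h(\Omega)-3h(V)-2\sum_{p \in \Sigma \setminus V}\En(\zeta p \mid \zeta|_V)-O(\kappa).
\end{equation}

Now let $W$ be a uniformly random subset of $\Sigma$. The substitution $V \mapsto V \cup \{p\}$, the chain rule and Lemma \ref{os}(1) give
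$$\E\sum_{p \in \Sigma \setminus V}\En(\zeta p \mid \zeta|_V)=\E\sum_{p \in V}\En(\zeta p \mid \zeta|_{V \setminus \{p\}}) \leq \E\,\En(\zeta|_V) \leq \E h(V)+O(\kappa).$$
By Lemma \ref{base} we have $\E h(V) \leq h(\Omega)/2+O(\kappa)$. So (\ref{beta}) yields $\E\beta(W) \geq h(\Omega)/2-O(\kappa)$, and we may fix $W$ with $\beta(W)+\beta(\Sigma \setminus W) \geq h(\Omega)-O(\kappa)$.

Let $\mathcal{P}_1$ and $\mathcal{P}_2$ be partitions attaining these two maxima, and let $\mathcal{P}=\mathcal{P}_1 \cup \mathcal{P}_2$. Let $N$ be the number of restrictions to $\Sigma$ of the elements of $A^8$ which preserve every block of $\mathcal{P}$. Then $N \geq N(W,\mathcal{P}_1)N(\Sigma \setminus W,\mathcal{P}_2)$, so
$$2\log N-y(\mathcal{P}) \geq h(\Omega)-O(\kappa).$$
As $\log N \leq y(\mathcal{P})$, this gives $\log N \geq h(\Omega)-O(\kappa)$. As $N \leq |A^8| \leq K^7|A|$, it also gives $y(\mathcal{P}) \leq h(\Omega)+O(\kappa)$.
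\end{proof}

\begin{lemma} \label{link}
There are a set $\Omega_0$ with $\Sigma \subseteq \Omega_0 \subseteq \Omega$ and a map $\varphi:\Omega_0 \to \Sigma$ with the following properties.
\begin{enumerate}
\item The map $\varphi$ is the identity on $\Sigma$, and its fibres have size at most $\lambda$.
\item Let $a \in A^8$ satisfy $a\Sigma=\Sigma$, and let $\Delta_a$ be the set of $v \in \Omega_0$ such that $av \in \Omega_0$ and $\varphi(av)=a\varphi(v)$. Then $h(\Omega \setminus \Delta_a)=O(\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v \in \Omega$ and $W \subseteq \Sigma$ let $f_v(W)$ be $1$ if $v \in \overline{W}$ and $0$ otherwise. Let $(W_1,W_2,W_3)$ be a random triple of subsets of $\Sigma$. The intersection of the $W_i$ is empty, and so is the intersection of the $\Sigma \setminus W_i$. Hence Lemma \ref{split} and repeated use of Lemma \ref{meet} show that both $\bigcap_i\overline{W_i}$ and $\bigcap_i(\Omega \setminus \overline{W_i})$ have entropy $O(\kappa)$. Let $\Omega_1$ be the set of $v$ for which $f_v(W_1)=f_v(W_2)=f_v(W_3)$ holds with probability at most $\eta_0$. By Lemma \ref{shearer}, $h(\Omega \setminus \Omega_1)=O(\kappa)$.

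For $v \in \Omega_1$ let $\varphi(v) \in \Sigma$ be a point supplied by Theorem \ref{arrow} for $f_v$. If $v \in \Sigma$, then $f_v(W)=1_{v \in W}$, so $v \in \Omega_1$ and we take $\varphi(v)=v$.

In the rest of the proof $W$ is a uniformly random subset of $\Sigma$, and $\triangle$ denotes symmetric difference. Let $P$ be the set of points of $\Sigma$ whose fibre has more than $\lambda$ elements. Then $|P| \leq n/\lambda$, so $h(P) \leq n$. Put $W'=W \triangle P$, which is also uniformly distributed. By Lemmas \ref{split} and \ref{meet},
$$h(\overline{W} \setminus \overline{W'} \mid W \setminus W')=O(\kappa).$$
The same holds with $W$ and $W'$ interchanged. As $W \setminus W'$ and $W' \setminus W$ are contained in $P$, we get $h(\overline{W} \triangle \overline{W'})=O(\kappa)$. If $\varphi(v) \in P$, then $f_v(W) \neq f_v(W')$ with probability at least $8/10$. So $h(\varphi^{-1}(P))=O(\kappa)$ by Lemma \ref{shearer}. Remove $\varphi^{-1}(P) \setminus \Sigma$ from $\Omega_1$, call the result $\Omega_0$, and restrict $\varphi$ to it. Then (1) holds and $h(\Omega \setminus \Omega_0)=O(\kappa)$.

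Let $a$ be as in (2), and put $Z=a^{-1}(\overline{aW})$. By Lemma \ref{split} and Lemma \ref{os}(3), both $h(Z \mid W)$ and $h(\Omega \setminus Z \mid \Sigma \setminus W)$ are $O(\kappa)$. Each of $\overline{W} \setminus Z$ and $Z \setminus \overline{W}$ therefore has entropy $O(\kappa)$ given $W$, and also given $\Sigma \setminus W$. By Lemma \ref{meet}, $h(\overline{W} \triangle Z)=O(\kappa)$.

Let $D$ be the set of $v \in \Omega_0$ with $av \in \Omega_0$ and $\varphi(av) \neq a\varphi(v)$. For $v \in D$ the events $\varphi(v) \in W$ and $\varphi(av) \in aW$ are independent and have probability $1/2$. So $f_v(W) \neq f_{av}(aW)$, which means that $v \in \overline{W} \triangle Z$, with probability at least $1/2-2/10$. Lemma \ref{shearer} gives $h(D)=O(\kappa)$. Finally, $\Omega \setminus \Delta_a$ is the union of $D$, $\Omega \setminus \Omega_0$ and $a^{-1}(\Omega \setminus \Omega_0)$, and the last set has entropy $O(\kappa)$ by Lemma \ref{os}(3).
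\end{proof}

\begin{proposition} \label{ag}
There is a standard subgroup $H$ with $|H| \leq e^{O(\kappa)}|A|$ such that the $K$-approximate group $A$ is covered by $e^{O(\kappa)}$ left cosets of $H$.
\end{proposition}

\begin{proof}
Take $\mathcal{P}$ from Lemma \ref{young} and $\Omega_0$, $\varphi$ from Lemma \ref{link}. Choose a map $\iota:\Omega_0 \to \{1,\ldots,\lfloor\lambda\rfloor\}$ which is injective on every fibre of $\varphi$. To each $a \in A^8$ which preserves every block of $\mathcal{P}$ attach the set $\Delta_a$, the restriction of $a$ to $\Omega \setminus \Delta_a$, and the map $v \mapsto \iota(av)$ on $\Delta_a$. By Lemma \ref{link}(2) and Lemma \ref{os}(1) there are at most $2^ne^{O(\kappa)}\lambda^n=e^{O(\kappa)}$ possibilities for these data. So they are constant on some set $M$ of such elements with $|M| \geq e^{-O(\kappa)}|A|$. Let $\Delta$ be the common value of $\Delta_a$ on $M$. It contains $\Sigma$.

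Fix $b \in M$. Since $b$ maps each fibre of $\varphi|_{\Delta}$ into a fibre of $\varphi$, the map $v \mapsto (\varphi(v),\iota(bv))$ is injective on $\Delta$. We use it to identify $\Delta$ with a set of pairs $\{(p,i) : p \in \Sigma,\ i \in I(p)\}$, where each $I(p)$ is nonempty.

Let $a \in M$ and $g=b^{-1}a$. Then $g$ fixes $\Omega \setminus \Delta$ pointwise, so it preserves $\Delta$. For $v \in \Delta$ we have
$$b\varphi(gv)=\varphi(bgv)=\varphi(av)=a\varphi(v), \qquad \iota(bgv)=\iota(av)=\iota(bv).$$
Thus $g$ acts on $\Delta$ by $(p,i) \mapsto (gp,i)$. In particular $I(p) \subseteq I(gp)$ for all $p \in \Sigma$, and going round the cycles of $g$ shows that equality holds.

Refine $\mathcal{P}$ according to the value of $I(p)$, and let $\Sigma_1,\ldots,\Sigma_t$ be the resulting blocks. Let $\Gamma=\prod_j\Sym(\Sigma_j)$ act on $\Delta$ through the first coordinate and trivially on $\Omega \setminus \Delta$. We have shown that $b^{-1}M \subseteq \Gamma$. Also $|\Gamma| \leq e^{y(\mathcal{P})} \leq e^{O(\kappa)}|A|$. The product $H$ of the groups $\Alt(\Sigma_j)$ with $|\Sigma_j| \geq 5$ is a standard subgroup, of index at most $24^n$ in $\Gamma$. Hence $|A^{16} \cap H| \geq |M^{-1}M \cap H| \geq 24^{-n}|M|$. The number of left cosets of $H$ which meet $A$ is at most $|A^{17}|/|A^{16} \cap H|=e^{O(\kappa)}$.
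\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $n$ is bounded, the trivial subgroup will do, provided that $C$ is large. So let $n$ be large, and let $P$ and $T$ be as in Theorem \ref{tao}. Put $L=K(\log n)^n$. Since $|AB| \geq \max\{|A|,|B|\}$, we have $|A|^{1/2}|B|^{1/2} \leq K\min\{|A|,|B|\}$. By Proposition \ref{ag}, applied to $P$, there is a standard subgroup $H$ with $|H| \leq L^{O(1)}\min\{|A|,|B|\}$ such that $P$ is covered by $L^{O(1)}$ left cosets of $H$. As $P=P^{-1}$, it is also covered by $L^{O(1)}$ right cosets. So $A \subseteq TP$ is covered by $L^{O(1)}$ left cosets of $H$, and $B \subseteq PT$ by $L^{O(1)}$ right cosets.

As long as $|H|>\min\{|A|,|B|\}$, replace a factor $\Alt(m)$ of $H$ by $\Alt(m-1)$, or delete it if $m=5$. Each step leaves the subgroup standard and divides its order by at most $\max\{n,60\}$. We end with a standard subgroup of order at most $\min\{|A|,|B|\}$ and of index $L^{O(1)}$ in the original one. It has the required properties.
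\end{proof}

\section{Proof of Theorem \ref{growth}} \label{proofgrowth}

We combine Theorem \ref{main} with the flattening argument of Bourgain and Gamburd, see \cite[Section 1.4]{T2}.

\begin{proof}[Proof of Theorem \ref{growth}]
Let $\mu$ be the uniform measure on $A$, let $\nu$ be the law of $a^{-1}a'$ for independent uniform $a,a' \in A$, and let $\nu_j$ be the convolution of $2^j$ copies of $\nu$. Conditioning on all factors but the last shows that
\begin{equation} \label{nonconc}
\nu_j(gH) \leq |G|^{-\gamma}
\end{equation}
for every $g \in \Sym(n)$ and every standard $H$ with $|H| \leq |G|^{1-\varepsilon}$. (For odd $g$ the left side is zero, since $H \leq G$.)

Let $\eta>0$ be small in terms of $\gamma$ and $\varepsilon$, and let $n$ be large in terms of $\eta$. Suppose that $\|\nu_j\|_2^2>|G|^{-1+3\varepsilon/2}$ and $\|\nu_{j+1}\|_2>|G|^{-\eta}\|\nu_j\|_2$. By Theorem \ref{bsg} there are a $|G|^{O(\eta)}$-approximate group $P$ and an element $x$ with $|P| \leq |G|^{1-\varepsilon}$ and $\nu_j(xP) \geq |G|^{-O(\eta)}$. By Theorem \ref{main}, the set $P$ is covered by $|G|^{O(\eta)}$ left cosets of a standard subgroup of order at most $|P|$. This contradicts (\ref{nonconc}).

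The norms $\|\nu_j\|_2$ are at most $1$ and do not increase with $j$. It follows that $\|\nu_j\|_2^2 \leq |G|^{-1+3\varepsilon/2}$ for $j=\lceil 1/\eta \rceil$. Fix this $j$ and put $m=2^j$.

Let $X$ be nonempty with $|X| \leq |G|^{1-2\varepsilon}$, and let $f$ be its indicator function. The function $\mu*f$ has sum $|X|$ and is supported on $AX$, so
$$\langle f,\nu*f \rangle=\|\mu*f\|_2^2 \geq |X|^2/|AX|.$$
Convolution with $\nu$ is a positive semidefinite operator. By Jensen's inequality applied to its spectral decomposition, and then by the Cauchy--Schwarz inequality,
$$\left(\frac{|X|}{|AX|}\right)^m \leq \frac{\langle f,\nu_j*f \rangle}{|X|} \leq |X|^{1/2}\|\nu_j\|_2 \leq |G|^{-\varepsilon/4}.$$
So we may take $\delta=\varepsilon/(4m)$. For the last assertion, start from $X=\{1\}$ and multiply on the left by $A_k,\ldots,A_1$ in turn. The size never decreases, and it is multiplied by at least $|G|^{\delta}$ at each step until it exceeds $|G|^{1-2\varepsilon}$.
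\end{proof}

\end{document}
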